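\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathbb K}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Spectral decompositions in free probability]{Spectral decomposition of free multiplicative Brownian motions and of polynomials in free variables}
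\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Brown measure, free Brownian motion, Haagerup--Schultz subspaces, decomposable operators, random matrix theory}

\begin{abstract}
We consider the element $xb_{s,\tau}$, where $b_{s,\tau}$ is a free multiplicative Brownian motion and $x$ is a freely independent initial condition satisfying a regularity condition. Our goal is to show that its Brown measure comes from a true spectral decomposition. We prove that on the Haagerup--Schultz subspace of any Borel set, the spectrum is exactly the support of the corresponding part of the Brown measure, with uniform resolvent bounds. The operator is decomposable and has a Schur form, normal plus quasinilpotent.

We obtain the same results for the sum and the product of any two free, nonscalar, regular elements, and for every matrix of $*$-polynomials in free semicircular and Haar unitary elements. This extends the theorem of Dykema and Haagerup on the circular element to all such polynomials, and in particular to the group algebras of free groups.

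The proof shows that these operators have no approximate Jordan chains, by analyzing the case of equality in a dimension inequality for free products.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Free multiplicative Brownian motions and their spectral subspaces}

Biane's \emph{free multiplicative Brownian motion} $b_t$ \cite{bianejfa} describes the large-$N$ behavior of Brownian motion in $GL(N;\C)$ \cite{kemp}. It belongs to a family $b_{s,\tau}$, with $s>0$ and $|\tau-s|\le s$, which also contains the free unitary Brownian motion. Let $x$ be freely independent of $b_{s,\tau}$. For unitary $x$, the Brown measure of $xb_{s,\tau}$ was found in work of Driver, Hall and Kemp \cite{dhk}, Ho and Zhong \cite{hz}, and Hall and Ho \cite{hho}. For non-negative $x$, Eaknipitsari and Hall \cite{eh}, extending work of Demni and Hamdi \cite{dem}, constructed an explicit closed set that carries the measure away from the origin. Brailovskaya, Cook, Kemp and Parraud \cite{bckp} proved that the Brown measure is the limiting eigenvalue distribution of the matrix model.

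These results say where the eigenvalues are. The eigenvalues of a matrix, however, also come with invariant subspaces, and these reduce the matrix to triangular form. Haagerup and Schultz \cite{hs} found a counterpart for any element $T$ of a tracial von Neumann algebra acting on a Hilbert space $H$. For each Borel set $B\subset\C$, there is an invariant subspace $H_T(B)$ that carries the part of the Brown measure $\mu_T$ lying in $B$. Their theorem gives no control of the \emph{spectrum} of $T$ on $H_T(B)$, which can be much larger than $\overline B$. Similarly, the Schur form of Dykema, Sukochev and Zanin \cite{dsz} has a triangular part whose Brown measure is $\delta_0$ but whose spectrum may be large. It is natural to ask when these subspaces decompose the operator itself.

\begin{definition}\label{dec.def}
We say that $T$ \emph{has a spectral decomposition} if the following hold.
\begin{enumerate}
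\item For each $r>0$ there is a constant $C_r$ such that
\[
\|(T|_{H_T(B)}-\lambda)^{-1}\|\le C_r
\]
for every Borel set $B$ and every $\lambda$ with $\dist(\lambda,B)\ge r$. The spectrum of $T|_{H_T(B)}$ is the closed support of $\mu_T|_B$.
\item For each $r>0$ there is $\theta_r>0$ such that the angle between $H_T(B_1)$ and $H_T(B_2)$ is at least $\theta_r$ whenever $\dist(B_1,B_2)\ge r$.
\item If two open sets $U_1$ and $U_2$ cover $\C$, there are closed sets $F_j\subset U_j$ with $H=H_T(F_1)+H_T(F_2)$.
\item We have $T=T_{\mathrm n}+T_{\mathrm q}$, where $T_{\mathrm n}$ is normal with law $\mu_T$ and $\spec(T_{\mathrm q})=\{0\}$. With respect to a chain of subspaces $H_T(B)$, the first term is diagonal and the second is upper triangular.
\end{enumerate}
\end{definition}

Points (1) and (3) imply that $T$ is \emph{decomposable} in the sense of Foia\c s \cite{ln}. Dykema and Haagerup \cite{dh} proved that the circular element, and more generally every DT-operator, is decomposable, using an explicit triangular model. See \cite{dnz} for related properties, and \cite{dk} for a proof that $\theta_r$ cannot be taken independent of $r$, even for the circular element. No such model is known for $xb_{s,\tau}$ or for a general polynomial in free variables. For these operators, so far as we know, earlier work concerns only the case $B=\C$ of Point (1), the statement that the spectrum is the support of the Brown measure. Hall and Ho \cite{hhspec} proved that statement for free multiplicative Brownian motion with a unitary initial condition. Following work of Miyagawa \cite{miy}, it was recently proved for polynomials in free semicircular elements by Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{ckmyz}.

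In this paper, we prove all four points for both classes of operators.

\subsection{The decomposition of $b_{s,\tau}$ with a regular initial condition}

\begin{definition}
An element $x$ is \emph{regular} if there is no $\alpha\in\spec(x)$ for which $x-\alpha$ has an inverse in $L^2$.
\end{definition}

For a normal element with law $\mu$, regularity means that
\begin{equation}\label{reg}
\int\frac{d\mu(t)}{|t-\alpha|^2}=\infty\quad\text{for all }\alpha\in\operatorname{supp}(\mu).
\end{equation}
For non-negative $x$, this condition appears in \cite[Section 3.2]{eh}. It holds for normal elements with finite spectrum, for semicircular elements, and for Haar unitaries.

\begin{theorem}\label{product.thm}
If $x$ and $y$ are freely independent, regular, and not scalars, then $xy$ and $x+y$ have spectral decompositions.
\end{theorem}

Regularity cannot simply be omitted. If $u$ is a Haar unitary and $x\ge0$ is free from $u$, with $x^{-1}$ in $L^2$ but unbounded, then the spectrum of $xu$ is a disk while the Brown measure is supported on an annulus \cite{hl}. We will show that $b_{s,\tau}$ is regular, and so obtain the following result.

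\begin{theorem}[Free multiplicative Brownian motion with regular initial condition]\label{bm.thm}
Let $s>0$ and $|\tau-s|\le s$. If $x$ is nonzero, regular, and freely independent of $b_{s,\tau}$, then $xb_{s,\tau}$ has a spectral decomposition.
\end{theorem}

We now outline the proof. The main step shows that, for $\lambda$ outside a countable set, $T=xy$ satisfies
\begin{equation}\label{introJ}
\|(T-\lambda)\xi\|\le C\,\|(T-\lambda)^2\xi\|^{\gamma}\,\|\xi\|^{1-\gamma}
\end{equation}
for some $\gamma>0$. This inequality holds for normal operators and fails for a Jordan block. It says that $T$ has no approximate Jordan chains. In the spirit of Putinar's work on hyponormal operators \cite{put}, it leads to a quantitative form of Bishop's property $(\beta)$ \cite{ln}, from which the four points follow.

To prove \eqref{introJ}, we write the eigenvalue equation as a system in which each row involves only one of the free algebras $\A_1,\dots,\A_n$. Every finite-dimensional space $\mathcal K\subset L^2$ satisfies
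\[
\sum_{i=1}^n\dim_{\A_i}\overline{\A_i\mathcal K}\ge(n-1)\dim\mathcal K .
\]
This is a form of the Fredholm module argument in Linnell's proof \cite{lin} of the Atiyah conjecture for free groups. The coordinates of an approximate solution of the system span a space for which equality nearly holds. This forces certain Gram matrices nearly to solve a finite set of analytic equations, similar to those in Lehner's norm formulas \cite{leh}. A Jordan chain would produce a second set of Gram matrices satisfying the same relations with a strict inequality. We exclude this by an argument of Perron--Frobenius type, and the \L ojasiewicz inequality makes the conclusion quantitative.

\subsection{The case of arbitrary polynomials}

The method allows any number of variables.

\begin{theorem}\label{poly.thm}
Let $x_1,\dots,x_n$ be freely independent normal elements that are regular and have no eigenvalues. Let $T$ be a square matrix whose entries are noncommutative polynomials in the $x_i$ and in the inverses of those $x_i$ that are invertible. Then $T$ has a spectral decomposition.
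\end{theorem}

The theorem covers every $*$-polynomial in free semicircular, circular, and Haar unitary elements. It also covers every element of the group algebra of a virtually free group, since such an element acts as a matrix over the group algebra of a free subgroup of finite index. In Section \ref{matrix.sec}, we draw consequences for the eigenvectors of random matrices.

\begin{remark}
The PDE method of \cite{dhk,eh} computes traces, whereas Definition \ref{dec.def} concerns operator norms, and we do not use that method here. We do not obtain an explicit exponent in \eqref{introJ}. We also do not decide whether Theorem \ref{bm.thm} holds for non-negative $x$ that violate \eqref{reg}.
\end{remark}

\section{Preliminaries}

\subsection{Free probability}

Let $(\A,\tr)$ be a von Neumann algebra with a faithful, normal, tracial state. For a matrix $Y$ over $\A$, we write $\E[Y]$ for the scalar matrix obtained by applying $\tr$ to each entry. We put $\Tr Y=\Tr\E[Y]$ and $\|Y\|_2^2=\Tr(Y^*Y)$. In $M_m(\A)$, an element that is surjective or bounded below is invertible. Thus the factors of an invertible product are invertible, and so are the diagonal blocks of an invertible triangular operator. Unbounded operators are multiplied in the $*$-algebra of operators affiliated with $M_m(\A)$.

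Suppose $\A$ is generated by freely independent von Neumann subalgebras $\A_1,\dots,\A_n$. A \emph{free module} is a Hilbert space $H$ with a normal representation of $\A$ and with orthogonal projections $e_1,\dots,e_n$, summing to $1$, such that $e_i^\perp=1-e_i$ satisfies
\begin{equation}\label{free}
e_i^\perp a\,e_i^\perp=\tr(a)\,e_i^\perp,\quad a\in\A_i .
\end{equation}
The basic example is $H=L^2(\A)$. Here $e_i$ projects onto the span of the reduced words that begin with a centered element of $\A_i$, and the vector $1$ is added to the range of $e_1$. A direct sum of free modules is a free module. Operators on $H$ act on $H^m$ coordinate by coordinate.

\subsection{Free Brownian motions}\label{bm.sec}

Let $w$ be a rotated elliptic free Brownian motion with $\tr(w(r)^*w(r))=sr$ and $\tr(w(r)^2)=(s-\tau)r$. As in \cite{hho,eh}, we put $b_{s,\tau}=b(1)$, where
\[
db(r)=b(r)\left(i\,dw(r)-\tfrac12(s-\tau)\,dr\right),\quad b(0)=1 .
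\]
The element $b_{s,\tau}$ is invertible. Its Brown measure is absolutely continuous in the plane if $\tau\ne0$ \cite{hho} and on the unit circle if $\tau=0$ \cite{bianejfa}, so it has no eigenvalues.

For each $n$, we can write $b_{s,\tau}=y_1\cdots y_n$, where the increments $y_j$ are freely independent and have the $*$-distribution of $b_{s/n,\tau/n}$. The operator-norm bound for free stochastic integrals \cite{bs} gives $y_1=1+iw(1/n)+O(1/n)$ in norm. Hence, for large $n$,
\begin{equation}\label{incr}
\|y_j-1\|^2\le C/n,\qquad\|y_j-\tr y_j\|_2^2\ge c/n .
\end{equation}

\subsection{The Brown measure and the Haagerup--Schultz subspaces}

The Brown measure $\mu_T$ is the probability measure whose logarithmic potential is $\tr\log|T-\lambda|$. It is supported in $\spec(T)$. If $p\in\A$ is a $T$-invariant projection, then $\mu_T$ is the average of the Brown measures of the two diagonal blocks of $T$, with weights $\tr p$ and $1-\tr p$. See \cite{brown}.

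\begin{theorem}[Haagerup--Schultz \cite{hs}; see also \cite{dsz}]\label{hs.thm}
For each Borel set $B$, there is a unique $T$-invariant projection $p_T(B)\in\A$ such that the Brown measures of the two diagonal blocks are concentrated on $B$ and on $B^c$, respectively. It belongs to the von Neumann algebra generated by $T$, and the following hold.
\begin{enumerate}
\item If $\mu_T(B_1\setminus B_2)=0$, then $p_T(B_1)\le p_T(B_2)$.
\item We have $1-p_T(B)=p_{T^*}(\{\bar z:z\notin B\})$.
\item If $\mu_T(\{|z|<r\})=0$, then every vector $\xi$ is the limit of a sequence $T^l\xi_l$ with $\limsup\|\xi_l\|^{1/l}\le1/r$.
\end{enumerate}
\end{theorem}

We write $H_T(B)$ for the range of $p_T(B)$.

\section{From Jordan chains to spectral decompositions}

In this section, $H=L^2(\A)$, and matrices over $\A$ act on $H^m$.

\subsection{Tame operators}

\begin{definition}
A holomorphic function $L(z)$ with values in $M_m(\A)$ is \emph{tame} at $z_0$ if there are constants $C,\nu$ and a neighborhood $U$ of $z_0$ such that
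\begin{equation}\label{tame}
\|f(z)\|\le Cr^{-\nu}\sup_{|w-z|\le r}\|L(w)f(w)\|
\end{equation}
whenever the closed disk $\{|w-z|\le r\}$ lies in $U$ and the $H^m$-valued function $f$ is holomorphic near it. An element $T$ is \emph{tame} if $T-\lambda$ is tame outside a closed countable set.
\end{definition}

Tameness does not depend on the local coordinate. Invertible functions are tame, a product of tame functions is tame, and $L\oplus I$ is tame if and only if $L$ is.

\begin{lemma}\label{jordantame.lem}
Suppose there are $C$ and $\gamma\in(0,1)$ such that, for all $z$ near $z_0$ and all $u,u'\in H^m$,
\begin{equation}\label{J}
\|u\|\le C\big(\|Lu\|+\|Lu'+L'u\|\big)^\gamma\big(\|u\|+\|u'\|\big)^{1-\gamma},
\end{equation}
where $L=L(z)$ and $L'=L'(z)$. Then $L$ is tame at $z_0$.
\end{lemma}

\begin{proof}
Let $\nu=1/\gamma$ and $r\le1$, and suppose $\|Lf\|\le1$ on a closed disk of radius $r$. Let $d(w)$ be the distance from $w$ to the boundary of the disk, and let $M=\sup d(w)^\nu\|f(w)\|$. Cauchy's estimates give
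\[
\|f\|+\|f'\|\le CMd^{-\nu-1},\qquad\|Lf\|+\|(Lf)'\|\le Cd^{-1}.
\]
Applying \eqref{J} with $u=f(w)$ and $u'=f'(w)$, we get $d^\nu\|f\|\le CM^{1-\gamma}$. Thus $M$ is bounded by a constant, which gives \eqref{tame}.
\end{proof}

\subsection{The decomposition of a tame operator}

\begin{prop}\label{tamedec.prop}
If $T$ and $T^*$ are tame, then $T$ has a spectral decomposition.
\end{prop}

The link with the Brown measure is the following lemma.

\begin{lemma}\label{inv.lem}
Let $S$ be an element of a tracial von Neumann algebra with $\mu_S(\{|z-\lambda|<r\})=0$. Suppose that every vector-valued polynomial $f$ satisfies
\[
\|f(\lambda)\|\le C\sup_{|w-\lambda|\le r/2}\|(S-w)f(w)\|.
\]
Then $S-\lambda$ is invertible and $\|(S-\lambda)^{-1}\|\le C$.
\end{lemma}

\begin{proof}
We may take $\lambda=0$. Given $\xi$, choose $\xi_l$ as in Point (3) of Theorem \ref{hs.thm}, and put $f_l(w)=\sum_{k<l}w^kS^{l-1-k}\xi_l$. Then $(S-w)f_l(w)=S^l\xi_l-w^l\xi_l$ tends to $\xi$, uniformly for $|w|\le r/2$. By hypothesis, $f_l(0)$ is a Cauchy sequence. Its limit $\eta$ satisfies $S\eta=\xi$ and $\|\eta\|\le C\|\xi\|$. Thus $S$ is surjective, and hence invertible with the stated bound.
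\end{proof}

\begin{proof}[Proof of Proposition \ref{tamedec.prop}]
Let $F$ be a closed countable set outside of which both $T-\lambda$ and its adjoint are tame, the latter as a function of $\bar\lambda$. Every point is the center of arbitrarily small closed annuli that miss $F$. Given $r>0$, we may therefore cover $\{|\lambda|\le\|T\|+1\}$ by finitely many disks, each compactly contained in the hole of a concentric annulus that misses $F$ and has outer radius less than $r/8$. Points $\lambda$ with $|\lambda|>\|T\|+1$ need no argument below.

\emph{Point (1).} We apply the maximum principle, followed by \eqref{tame} at the points of the annulus. This gives the hypothesis of Lemma \ref{inv.lem} for $T$, with a constant depending only on $r$. The hypothesis passes to the restriction of $T$ to $H_T(B)$, and the resolvent bound follows. Since $B$ may be replaced by its intersection with the support of $\mu_T|_B$, the spectrum of the restriction lies in that support. The reverse inclusion always holds.

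If $\lambda$ stays in a compact set that misses $F$, we can use \eqref{tame} directly and obtain
\begin{equation}\label{polybound}
\|(T|_{H_T(B)}-\lambda)^{-1}\|\le C\max\big(1,\dist(\lambda,B)^{-\nu}\big),
\end{equation}
uniformly in $B$. The same statements hold for $T^*$.

\emph{Point (2).} We may assume $B_j\subset\spec(T)$. Surround $B_1$ by a contour made of edges of a grid of mesh $r/10$ and lying at distance at least $r/4$ from $B_1\cup B_2$. Its length is bounded in terms of $r$ and $\|T\|$. By Point (1), the corresponding Riesz idempotent of $T|_{H_T(B_1\cup B_2)}$ has norm bounded in terms of $r$. It is the identity on $H_T(B_1)$ and zero on $H_T(B_2)$, which bounds the angle from below.

\emph{Point (3).} Choose closed sets $F_j\subset U_j$ whose interiors cover $\spec(T)$. The two sets $\spec(T)\setminus F_j$ are then at positive distance. By Point (2) for $T^*$ and Theorem \ref{hs.thm}, the spaces $H_T(F_j)^\perp$ meet at a positive angle. Hence $p_T(F_1)+p_T(F_2)$ is invertible, as needed.

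\emph{Point (4).} Take a half-open square containing $\spec(T)$ and subdivide it dyadically. Order the squares of each generation lexicographically, so that the four children of a square are consecutive. For a square $\Box$, let $B$ be the union of its predecessors in the same generation. Put
\[
p_\Box=p_T(B\cup\Box)-p_T(B),\qquad S_\Box=p_\Box Tp_\Box .
\]
The Brown measure of $S_\Box$ is concentrated on $\Box$. We claim that
\begin{equation}\label{block}
\|(S_\Box-\lambda)^{-1}\|\le C'_r\quad\text{if }\dist(\lambda,\Box)\ge r,
\end{equation}
with a constant independent of $\Box$ and of its generation.

The operator $S_\Box$ is a diagonal block both of $T|_{H_T(B\cup\Box)}$ and of the compression of $T$ to $H_T(B)^\perp$. We use \eqref{polybound} for $T$ at points outside $\overline B$, and for $T^*$ at points interior to $B$. On the annulus attached to $\lambda$, this gives
\[
\log\|(S_\Box-w)^{-1}\|\le C+\nu\log^+\big(1/\dist(w,\partial B)\big).
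\]
Now, $B$ is a union of at most three squares from each generation, and those of generation greater than $j$ all lie in one square of generation $j$. The $\eps$-neighborhood of $\partial B$ therefore has area $O(\eps)$, uniformly in $\Box$. So the integral of the right-hand side over the annulus is uniformly bounded.

For a polynomial $f$, the function $\log\|f\|$ is subharmonic. By averaging Poisson integrals, $\log\|f(\lambda)\|$ is at most its integral against a probability measure of bounded density on the annulus. Writing $f=(S_\Box-w)^{-1}(S_\Box-w)f$ there, we obtain the hypothesis of Lemma \ref{inv.lem} for $S_\Box$, with a uniform constant. This proves \eqref{block}.

Let $z_\Box$ be the center of $\Box$. The normal operators $\sum_\Box z_\Box p_\Box$, summed over generation $l$, converge in norm at the rate $O(2^{-l})$. Their limit $T_{\mathrm n}$ is normal, has law $\mu_T$, and commutes with every $p_\Box$. For each $l$, the operator $T_{\mathrm q}=T-T_{\mathrm n}$ is upper triangular, with diagonal blocks $S_\Box-z_\Box+O(2^{-l})$. Fix $\zeta\ne0$. By \eqref{block} with $r=|\zeta|/2$, all these blocks remain invertible after subtracting $\zeta$, once $l$ is large. Thus $\zeta\notin\spec(T_{\mathrm q})$.
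\end{proof}

\section{The absence of Jordan chains}\label{jordan.sec}

\subsection{Statement of results}

Let $\A$ be generated by freely independent subalgebras $\A_1,\dots,\A_n$.

\begin{definition}
A \emph{system} is a matrix $L\in M_m(\A)$ whose rows are grouped into blocks $L_1,\dots,L_n$, where $L_i$ consists of the first $r_i\ge0$ rows of an invertible matrix $\Theta_i\in M_m(\A_i)$. We put $k_i=m-r_i$ and let $X_i$ consist of the last $k_i$ columns of $\Theta_i^{-1}$. We let $\pi_i\in M_m(\A_i)$ be the projection onto $V_i=\ker L_i=\ran X_i$.
\end{definition}

Thus $\Tr\pi_i=k_i$, $\sum k_i=(n-1)m$, and $\|u-\pi_iu\|\le C\|L_iu\|$. For a subspace $Z\subset\C^m$, we write $\dim(V_i\cap Z)$ for the trace of the projection onto $V_i\cap(Z\otimes H)$.

\begin{definition}
A system is \emph{simple} if
\begin{equation}\label{simple}
\sum_i\dim(V_i\cap Z)<(n-1)\dim Z\quad\text{whenever }0\ne Z\ne\C^m .
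\end{equation}
It is \emph{regular} if, for each $i$ and each scalar matrix $P\ge0$, the operator $X_i^*PX_i$ is invertible whenever it has an inverse in $L^1$.
\end{definition}

The first notion is modeled on the simple Brascamp--Lieb data of \cite{bcct}. The rest of the section is devoted to the following theorem.

\begin{theorem}\label{family.thm}
Let $L(z)$ be a family of simple regular systems over a connected Riemann surface, with each $\Theta_i(z)$ holomorphic. If $L(z)$ is invertible for at least one $z$, then $L$ is tame outside a closed discrete set.
\end{theorem}

\subsection{Gram matrices}

Let $H$ be a free module. For $\xi\in H^m$, let $\Gamma(\xi)$ be the Gram matrix $(\langle\xi^a,\xi^b\rangle)_{a,b}$ of its coordinates, the inner product being linear in the first variable. For a scalar matrix $P$, we have $\langle P\xi,\xi\rangle=\Tr(P\Gamma(\xi))$. If $\eta=e_i^\perp\eta$ and $Y$ is a matrix over $\A_i$, then \eqref{free} gives
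\begin{equation}\label{gram}
e_i^\perp Y\eta=\E[Y]\eta,\qquad\Gamma(Y\eta)=\E[Y\Gamma(\eta)Y^*].
\end{equation}

For a projection $\pi\in M_m(\A_i)$ and a scalar matrix $P\ge0$, let $\Pi(P)$ be the inverse of $\pi P\pi$ on the range of $\pi$. It may be unbounded, and we put $\Tr\Pi(P)=\infty$ if it does not exist. When it is in $L^1$, the operator $\Pi=\Pi(P)$ satisfies
\begin{equation}\label{Pi}
\Pi P\pi=\pi,\qquad\Pi P\Pi=\Pi,\qquad\Tr(P\Pi)=\Tr\pi .
\end{equation}
For $\pi=\pi_i$, we have $\Pi(P)=X_i(X_i^*PX_i)^{-1}X_i^*$.

\begin{lemma}\label{basic.lem}
Let $\pi\in M_m(\A_i)$ be a projection with $\Tr\pi=k$. Suppose $\xi\in\pi H^m$ and $\Gamma(\xi)\le1$. Put $\eta=e_i^\perp\xi$ and $P=\Gamma(\eta)$. Then for every positive definite scalar matrix $A$, the operator $\Pi=\Pi(P+A)$ satisfies
\begin{equation}\label{basic}
\|(P+A)^{1/2}(\xi-\Pi\eta)\|^2+\Tr(A\Pi)\le k-\Tr P+\Tr(A\Gamma(\xi)).
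\end{equation}
In particular, $\|e_i^\perp\xi\|^2=\Tr P\le k$.
\end{lemma}

\begin{proof}
We expand the square, using \eqref{gram} and \eqref{Pi}. The three terms are
\begin{align*}
\langle(P+A)\xi,\xi\rangle&\le\Tr P+\Tr(A\Gamma(\xi)),\\
\langle(P+A)\xi,\Pi\eta\rangle&=\langle\xi,\eta\rangle=\Tr P,\\
\langle(P+A)\Pi\eta,\Pi\eta\rangle&=\Tr(P\Pi)=k-\Tr(A\Pi).
\end{align*}
This gives \eqref{basic}. The last statement follows by letting $A$ tend to zero.
\end{proof}

\begin{definition}
A \emph{datum} for a system is a tuple $Q=(Q_1,\dots,Q_n)$ of non-negative $m\times m$ matrices for which $G=\sum Q_i$ is invertible. We put $P_i=G-Q_i$, and we let $\Pi_i$ be $\Pi(G^{-1}P_iG^{-1})$ for the projection $\pi_i$. When every $\Pi_i$ is in $L^1$, the \emph{defect} of $Q$ is the tuple $D(Q)$ with entries
\[
D_i=G-\E[\Pi_i].
\]
\end{definition}

Under a change of basis $g$ of $\C^m$, the space $V_i$ is replaced by $gV_i$, and each of $Q_i$, $\Pi_i$, $D_i$ transforms by $Y\mapsto gYg^*$. We can therefore always arrange that $G=1$.

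\begin{definition}
An \emph{$\eps$-subsolution} consists of vectors $\xi\in H^m$ and $\xi_i\in V_i$, for some free module $H$, with $1\le\|\xi\|\le2$ and
\[
\|e_i^\perp(\xi-\xi_i)\|\le\eps,\qquad\Gamma(\xi_i)\le\Gamma(\xi)+\eps .
\]
To it we attach the matrices $Q_i=\Gamma(e_i\xi)$, so that $G=\Gamma(\xi)$ and $P_i=\Gamma(e_i^\perp\xi)$.
\end{definition}

\begin{prop}\label{sub.prop}
Consider a continuous family of simple systems over a compact metric space. For small $\eps$, every $\eps$-subsolution satisfies the following, with uniform constants.
\begin{enumerate}
\item We have $G\ge c>0$ and $\Tr(G^{-1}P_i)=k_i+O(\eps)$.
\item If $\eps=0$, then $\Pi_i\in L^1$ and $D_i\ge\Gamma(\xi)-\Gamma(\xi_i)$.
\item If the systems are regular, then $X_i^*G^{-1}P_iG^{-1}X_i\ge c$, and
\[
\xi_i=\Pi_iG^{-1}e_i^\perp\xi+O(\sqrt\eps),\qquad D_i=\Gamma(\xi)-\Gamma(\xi_i)+O(\sqrt\eps).
\]
\end{enumerate}
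\end{prop}

\begin{proof}
Suppose that along some sequence, $\eps\to0$, the parameter tends to $z_0$, and $G$ tends to a singular matrix. After a change of basis, the limit is the orthogonal projection $\rho$ onto a subspace $Z$, with $0\ne Z\ne\C^m$. Let $\pi_i$ refer to $z_0$. Both $(1-\rho)\xi_i$ and $(1-\pi_i)\xi_i$ tend to zero. Hence, if $\pi$ is the spectral projection of $2-\rho-\pi_i$ for an interval $[0,t]$ with $t>0$, then $\xi_i-\pi\xi_i\to0$. Lemma \ref{basic.lem}, applied to $(1-o(1))\pi\xi_i$, gives $\limsup\|e_i^\perp\xi\|^2\le\Tr\pi$. As $t\to0$, this trace tends to $\dim(V_i\cap Z)$. But
\[
\sum_i\|e_i^\perp\xi\|^2=(n-1)\|\xi\|^2\longrightarrow(n-1)\dim Z,
\]
which contradicts \eqref{simple}. Thus $G\ge c$.

The changes of basis that make $G=1$ now lie in a compact set, which we absorb into the parameter space. So we take $G=1$. After multiplying $\xi_i$ by $1-O(\eps)$, we may assume $\Gamma(\xi_i)\le1$. Put $\tilde P_i=\Gamma(e_i^\perp\xi_i)=P_i+O(\eps)$. Lemma \ref{basic.lem} gives $\Tr\tilde P_i\le k_i$, while $\sum\Tr P_i=(n-1)m=\sum k_i$. This proves Point (1).

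If $\eps=0$, we replace $A$ by $tA$ in \eqref{basic}, divide by $t$, and let $t\to0$. By monotone convergence, $\Tr(A\Pi_i)\le\Tr(A\Gamma(\xi_i))$ for all $A>0$. This proves Point (2).

For Point (3), we may assume $\eps>0$. Taking $A=\eps I$ in \eqref{basic}, we find that $\Pi=\Pi(\tilde P_i+\eps)$ satisfies
\begin{equation}\label{two}
\Tr\Pi\le C,\qquad\|(\tilde P_i+\eps)^{1/2}(\xi_i-\Pi e_i^\perp\xi_i)\|^2\le C\eps .
\end{equation}
The function $\Tr\Pi(P)=\sup_{t>0}\Tr\Pi(P+t)$ is lower semicontinuous in $P$ and the parameter $z$. So the pairs $(z,P)$ with $0\le P\le2$ and $\Tr\Pi(P)\le C$ form a compact set. By regularity, $X_i^*PX_i$ is invertible on this set, and therefore uniformly bounded below. Since $\xi_i-\Pi e_i^\perp\xi_i$ belongs to $V_i$, its norm is $O(\sqrt\eps)$ by \eqref{two}. Replacing $\tilde P_i+\eps$ by $P_i$ causes errors of size $O(\eps)$. Finally, $\Gamma(\Pi_ie_i^\perp\xi)=\E[\Pi_iP_i\Pi_i]=\E[\Pi_i]$, which gives the formula for $D_i$.
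\end{proof}

\subsection{The defect of a datum}

\begin{lemma}\label{dich.lem}
Let $Q$ be a datum for a simple system, with $\Pi_i\in L^1$ and $D_i\ge0$ for all $i$. If $D(Q)\ne0$, then the following hold.
\begin{enumerate}
\item The space $\C^m$ is the direct sum of the spaces $S_i=\ran Q_i$, and $\dim S_i=r_i$.
\item Each $V_i$ is the graph of an operator $a_i$ from $\hat S_i=\bigoplus_{j\ne i}S_j$ to $S_i$, with entries in $L^2(\A_i)$ and with $\E[a_i]=0$.
\item For $Q$, and for any other datum with the same ranges $S_i$,
\begin{equation}\label{defect}
D_i=Q_i-\E[a_iP_ia_i^*].
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Take $G=1$. By \eqref{Pi}, $\Tr(P_iD_i)=\Tr P_i-k_i$. These numbers are non-negative and sum to zero. Hence $P_iD_i=0$ and $\Tr P_i=k_i$.

For the moment, define $S_i=\ker P_i$. On this space, $Q_i=1$ and $Q_j=0$ for $j\ne i$. The spaces $S_i$ are therefore mutually orthogonal, and $P_iv=v$ for $v\in\hat S_i$. For such a vector, $D_iv=0$, that is, $\E[\Pi_i]v=v$. Then \eqref{Pi} gives
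\[
\E[(\Pi_iv-v)^*P_i(\Pi_iv-v)]=|v|^2-2|v|^2+|v|^2=0 .
\]
So $a_iv:=\Pi_iv-v$ takes values in $S_i$ and is centered. The graph of $a_i$ lies in $V_i\cap S$, where $S=\bigoplus S_j$. It follows that
\[
\sum_i\dim(V_i\cap S)\ge\sum_i\dim\hat S_i=(n-1)\dim S,
\]
and $S$ must be $0$ or $\C^m$. If $S=0$, every $P_i$ is invertible and $D(Q)=0$. Thus $S=\C^m$, and $Q_i$ is the projection onto $S_i$. Since $\dim\hat S_i=\Tr P_i=k_i$, the graph of $a_i$ is all of $V_i$.

Now take any datum with the same ranges. In a basis in which its $G$ equals $1$, its $Q_i$ are orthogonal projections, and $\Pi_i=(P_i+a_i)(P_i+a_i)^*$. This shows that $a_i$ is in $L^2$ and, since $\E[a_i]=0$, it gives \eqref{defect}.
\end{proof}

\begin{lemma}\label{key.lem}
Let $Q^0$ and $Q$ be data for a simple system, with all the operators $\Pi_i$ bounded and with $Q_i^0\le Q_i$. If $D(Q^0)=0$ and $D(Q)\ge0$, then $D(Q)=0$.
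\end{lemma}

\begin{proof}
Suppose $D(Q)\ne0$ and apply Lemma \ref{dich.lem}. The range of $Q_i^0$ lies in $S_i$, and it equals $S_i$ because $\sum Q_i^0$ is invertible. Let $t$ be the largest number for which $Y_i=Q_i-tQ_i^0$ is non-negative for every $i$. Applying \eqref{defect} to both data gives
\[
\E\Big[a_i\Big(\sum_{j\ne i}Y_j\Big)a_i^*\Big]=Y_i-D_i(Q)\le Y_i .
\]
Thus $a_i$ maps $\bigoplus_{j\ne i}\ran Y_j$ into $\ran Y_i$. The space $Z=\bigoplus\ran Y_j$ therefore satisfies $\sum_i\dim(V_i\cap Z)\ge(n-1)\dim Z$. It is not $\C^m$, by the choice of $t$. Hence $Z=0$, so that $Y_i=0$ and $D_i(Q)=0$ for all $i$. This is a contradiction.
\end{proof}

\subsection{The Jordan inequality}

We use the \L ojasiewicz inequality in the following form \cite[Theorem 6.4]{bm}. If $\varphi$ and $\psi$ are continuous subanalytic functions on a compact subanalytic set, and $\varphi$ vanishes wherever $\psi$ does, then $|\varphi|\le C|\psi|^\alpha$ for some $C$ and some $\alpha>0$.

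\begin{prop}\label{jordan.prop}
Let $L(z)$ be a holomorphic family of simple regular systems near a closed disk $\Delta$. Suppose that
\begin{equation}\label{nonsplit}
\sum_i\|(L_i'+L_iY)X_i\|_2\ge c>0\quad\text{for all }z\in\Delta\text{ and }Y\in M_m(\C).
\end{equation}
Then \eqref{J} holds on $\Delta$, for some $C$ and $\gamma$.
\end{prop}

\begin{proof}
Let $H=L^2(\A)$, $\|u\|=1$, and $R=1+\|u'\|$. Let $\delta>\|Lu\|+\|Lu'+L'u\|$. It suffices to prove
\begin{equation}\label{goal}
1\le CR\delta^\alpha
\end{equation}
for some $\alpha>0$, since the power $1/(1+\alpha)$ of this inequality is \eqref{J} with $\gamma=\alpha/(1+\alpha)$. We may assume that $\delta$ is small. Below, $\alpha$ may decrease from line to line.

\emph{Step 1: the first subsolution.} Put $u_i=\pi_iu=u+O(\delta)$. The vectors $u,u_i$ form an $O(\delta)$-subsolution. Let $Q^0$ be its datum, and let $G$, $P_i$, $\Pi_i$ refer to $Q^0$. By Proposition \ref{sub.prop},
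\begin{equation}\label{step1}
G\ge c,\qquad D(Q^0)=O(\sqrt\delta),\qquad u_i=\Pi_iG^{-1}e_i^\perp u+O(\sqrt\delta).
\end{equation}

Let $q$ and $q_i$ be the projections of $H$ onto the spans of the coordinates of $u$ and of $u_i$. Both have rank $m$, and $\|q-q_i\|=O(\delta)$. Let $h_i\ge q_i$ be the projection onto the closure of $\A_iq_iH$. It commutes with $\A_i$.

Since $u_i=X_iy$ for some $y\in H^{k_i}$, any finite orthonormal family in $\A_iq_iH$ lies in the range of a matrix over $\A_i$ with $k_i$ columns. The range projection of such a matrix has trace at most $k_i$. Lemma \ref{basic.lem} then shows that $\|e_i^\perp h_i\|_{\mathrm{HS}}^2\le k_i$, where $\|\cdot\|_{\mathrm{HS}}$ is the Hilbert--Schmidt norm on $H$. On the other hand,
\[
\|e_i^\perp q_i\|_{\mathrm{HS}}^2=\Tr(G^{-1}P_i)+O(\delta)=k_i+O(\delta).
\]
Subtracting, we get $\|e_i^\perp(h_i-q_i)\|^2=O(\delta)$, and therefore
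\begin{equation}\label{hq}
\|e_i^\perp(h_i-q)\|=O(\sqrt\delta).
\end{equation}

\emph{Step 2: the second subsolution.} Write $qu'=Yu$, where $Y$ is a scalar matrix with $\|Y\|\le CR$. Put
\[
v=u'-Yu,\qquad w_i=h_iv,\qquad K_i=L_i'+L_iY .
\]
Then $qv=0$, $\|v\|\le R$, and $L_iv=-K_iu_i+O(R\delta)$. The coordinates of $K_iu_i$ lie in the range of $h_i$. Applying $h_i$ and $1-h_i$, and using \eqref{hq}, we obtain
\begin{equation}\label{step2}
\begin{gathered}
L_iw_i=-K_iu_i+O(R\delta),\qquad L_i(v-w_i)=O(R\delta),\\
e_i^\perp w_i=O(R\sqrt\delta).
\end{gathered}
\end{equation}
Also, $\Gamma(v)=\Gamma(w_i)+\Gamma(v-w_i)$. In the free module $H\oplus H$, the vectors
\[
\xi=u\oplus R^{-1}v,\qquad\xi_i=u_i\oplus R^{-1}\pi_i(v-w_i)
\]
therefore form an $O(\sqrt\delta)$-subsolution. Its datum $Q$ satisfies $Q_i\ge Q_i^0$. By Proposition \ref{sub.prop},
\begin{equation}\label{DQ}
D_i(Q)=R^{-2}\Gamma(w_i)+O(\delta^{1/4}).
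\end{equation}

\emph{Step 3: the defect is small.} The defect is a real-analytic function of $z$ and of the Hermitian matrices $Q_i$, on the open set where $G$ and the operators $X_i^*G^{-1}P_iG^{-1}X_i$ are invertible. By Proposition \ref{sub.prop}, the points $(z,Q^0)$ and $(z,Q)$ stay in a fixed compact subset of this open set. We cover the possible triples $(z,Q^0,Q)$ by finitely many closed balls on which both defects are analytic. We intersect each ball with the semialgebraic set defined by $z\in\Delta$ and $0\le Q_i^0\le Q_i$. On each intersection, Lemma \ref{key.lem} and the \L ojasiewicz inequality give
\[
\|D(Q)\|\le C\big(\|D(Q^0)\|+\|D(Q)_-\|\big)^\alpha ,
\]
where the subscript denotes the negative part. By \eqref{step1} and \eqref{DQ}, it follows that $\|w_i\|\le CR\delta^\alpha$. Then \eqref{step2} gives $\|K_iu_i\|\le CR\delta^\alpha$.

\emph{Step 4: conclusion.} By \eqref{gram} and \eqref{Pi},
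\[
\|K_i\Pi_iG^{-1}e_i^\perp u\|^2=\Tr(K_i\Pi_iK_i^*)\ge c\|K_iX_i\|_2^2 .
\]
Together with \eqref{step1} and Step 3, this shows that $\|K_iX_i\|_2\le CR\delta^\alpha$ for every $i$. Now \eqref{goal} follows from \eqref{nonsplit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{family.thm}]
In a local coordinate, consider the linear map $\Lambda_z:Y\mapsto(L_iYX_i)_i$ on $M_m(\C)$, and the vector $\kappa_z=(L_i'X_i)_i$. Both are holomorphic in $z$, with values in a fixed Hilbert space. Outside a closed discrete set, the dimensions of $\ran\Lambda_z$ and of $\ran\Lambda_z+\C\kappa_z$ take their maximal values. Let $\Sigma'$ be the complement of that set. It is connected.

Suppose the two maximal values differ. Then the distance from $\kappa_z$ to $\ran\Lambda_z$ is positive and continuous on $\Sigma'$, so \eqref{nonsplit} holds locally. Proposition \ref{jordan.prop} and Lemma \ref{jordantame.lem} show that $L$ is tame on $\Sigma'$.

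Suppose the two values agree. Near each $z_0\in\Sigma'$, there is a holomorphic $Y(z)$ with $(L_i'+L_iY)X_i=0$ for all $i$. This means that $L_i'+L_iY=M_iL_i$ with $M_i$ holomorphic. Thus $L'=ML-LY$, where $M=\bigoplus M_i$. Solving this linear equation gives $L(z)=g_1(z)L(z_0)g_2(z)$ with $g_1$ and $g_2$ invertible. Invertibility of $L(z)$ is therefore locally constant on $\Sigma'$. It holds on a nonempty open set, and hence on all of $\Sigma'$. So $L$ is again tame on $\Sigma'$.
\end{proof}

\section{The case of products and sums}

\subsection{Two regular elements}

\begin{proof}[Proof of Theorem \ref{product.thm}]
The hypotheses are preserved by taking adjoints and by exchanging $x$ and $y$. By Proposition \ref{tamedec.prop}, it suffices to show that $xy$ and $x+y$ are tame. For $\lambda\ne0$, consider the system
\[
L(\lambda)=\begin{pmatrix}-y&1\\-\lambda&x\end{pmatrix},\qquad V_1=\ran\begin{pmatrix}1\\y\end{pmatrix},\quad V_2=\ran\begin{pmatrix}x\\\lambda\end{pmatrix}.
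\]
Row and column operations that do not depend on $\lambda$ reduce $L(\lambda)$ to $(xy-\lambda)\oplus1$.

The system is regular. Indeed, only matrices $P$ of rank one need to be checked. For these, $X_i^*PX_i$ may be taken to be $|c_1+c_2y|^2$ or $|c_1+c_2x|^2$, and we use the regularity of $y$ and $x$.

Let $m_x(\alpha)<1$ be the trace of the projection onto $\ker(x-\alpha)$, and similarly for $y$. For the lines spanned by $(1,0)$ and $(0,1)$, the left-hand side of \eqref{simple} is $m_y(0)$ and $m_x(0)$, respectively. For the line spanned by $(1,\beta)$ with $\beta\ne0$, it is $m_y(\beta)+m_x(\lambda/\beta)$. So the system is simple unless $\lambda=\alpha\beta$ with $m_x(\alpha)+m_y(\beta)\ge1$. There are only finitely many such pairs, because $\sum m_x\le1$ and $\sum m_y\le1$. Since $L(\lambda)$ is invertible for large $\lambda$, Theorem \ref{family.thm} shows that $xy$ is tame.

For $x+y$, we replace the second row of $L$ by $(x-\lambda,\ 1)$. The argument is the same, with exceptional points $\lambda=\alpha+\beta$.
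\end{proof}

\subsection{Regularity of $b_{s,\tau}$}

\begin{prop}\label{breg.prop}
The element $b=b_{s,\tau}$ is regular.
\end{prop}

\begin{proof}
Suppose $b-\beta$ has an inverse in $L^2$. We must show that it is invertible, and we may assume $\beta\ne0$. Write $b=y_1\cdots y_n$ as in Section \ref{bm.sec}, with $n$ large. Let $\A_j$ be generated by $y_j$, and let $\omega$ be the principal $n$th root of $\beta$. With indices taken modulo $n$, consider the system
\[
L_ju=\omega u^{j-1}-y_ju^j .
\]
Elimination reduces $L$ to $(b-\beta)\oplus I$. So $L^{-1}$ has entries in $L^2$, and we must show that it is bounded.

The system is simple. Since $y_j$ has no eigenvalues, $\dim(V_j\cap Z)=\dim Z-1$ unless the coordinates $j-1$ and $j$ both vanish on $Z$. Let $J$ be the set of coordinates that do not vanish identically on $Z$. For $0\ne Z\ne\C^n$, the set $J\cup(J+1)$ has more than $\dim Z$ elements, which gives \eqref{simple}.

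\emph{Step 1: a datum with nonzero defect.} Let $u\in L^2(\A)^n$ solve $L_ju=1$ for all $j$, and put $\xi=u-\E[u]$. Let $h_j$ be the projection onto $L^2(\A_j)$, which commutes with $\A_j$. Since $L_j\xi\in\A_j$, the vector $\xi_j=(1-h_j)\xi$ lies in $V_j$. Moreover,
\[
e_j^\perp h_j\xi=0,\qquad\Gamma(\xi)-\Gamma(\xi_j)=\Gamma(h_j\xi).
\]
The vectors $h_j\xi$ are not all zero. Otherwise $L\xi=0$, so that $u$ is a scalar vector, and $L_ju=1$ would force $u^j=0$ for all $j$. After scaling, we thus have a $0$-subsolution.

The shift $y_j\mapsto y_{j+1}$ extends to a trace-preserving automorphism of $\A$. Combined with the shift of the coordinates, it permutes the rows of $L$. We take the direct sum of the $n$ shifted copies of our subsolution, each in the correspondingly relabeled free module, and rescale. The resulting datum $Q$ is shift invariant. By Proposition \ref{sub.prop}, its defect is non-negative and nonzero.

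Lemma \ref{dich.lem} now shows that $Q_l=v_lv_l^*$, for a basis of the form $v_l=(\sigma_{j-l})_j$. It also provides centered elements $a_{jl}\in L^2(\A_j)$, for $l\ne j$, with
\begin{equation}\label{ajl}
(L_jv_j)\,a_{jl}=-L_jv_l,\qquad\sum_{l\ne j}\|a_{jl}\|_2^2=\kappa<1 .
\end{equation}

\emph{Step 2: the elements $L_jv_j$ are invertible.} By symmetry, we take $j=0$. Put $c_i=L_0v_{-i}=\omega\sigma_{i-1}-\sigma_iy_0$. Then \eqref{ajl} gives $\sum_i\|c_i\|_2^2\le2\|c_0\|^2$. In particular $c_0\ne0$, since otherwise all the $\sigma_i$ would vanish.

Suppose $c_0$ is not invertible. Then $\sigma_0\ne0$, and we may divide through to make $\sigma_0=1$. Now $\omega\sigma_{-1}\in\spec(y_0)$, so $\|c_0\|^2\le C/n$ by \eqref{incr}. Splitting each $c_i$ into its mean and its centered part, and using \eqref{incr} again, we get
\[
\sum_i|\omega\sigma_{i-1}-\sigma_i\tr y_0|^2+\frac cn\sum_i|\sigma_i|^2\le\frac Cn .
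\]
Thus $\sum|\sigma_i|^2$ is bounded independently of $n$. But $\omega$ and $\tr y_0$ tend to $1$ as $n\to\infty$, so the same inequality forces $\sigma_i\to1$ for every fixed $i$. For large $n$, this is a contradiction.

\emph{Step 3: conclusion.} The $a_{jl}$ are now bounded. In the basis $(v_l)$, the matrix $L$ is an invertible diagonal matrix times $1-a$, where $a=(a_{jl})$ has zero diagonal. Suppose $\|\eta\|=1$ and $\|\eta-a\eta\|=\delta\le1$. By \eqref{free}, we have $e_j^\perp a_{jl}e_j^\perp=0$, and the row $(e_j^\perp a_{jl})_l$ has squared norm at most $\kappa$. Hence
\[
\sum_j\|e_j^\perp\eta^j\|^2\le\kappa\sum_j\sum_{l\ne j}\|e_j\eta^l\|^2+O(\delta)=\kappa\sum_l\|e_l^\perp\eta^l\|^2+O(\delta).
\]
So $\eta^l=e_l\eta^l+O(\sqrt\delta)$. Then \eqref{gram} gives
\[
\|\eta^j\|^2=\sum_{l\ne j}\|a_{jl}\|_2^2\|\eta^l\|^2+O(\sqrt\delta)\le\kappa\max_l\|\eta^l\|^2+O(\sqrt\delta)
\]
for every $j$. This is impossible for small $\delta$. Thus $L$ is bounded below, and hence invertible.
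\end{proof}

\begin{proof}[Proof of Theorem \ref{bm.thm}]
If $x$ is not a scalar, we combine Theorem \ref{product.thm} and Proposition \ref{breg.prop}. If $x$ is a nonzero scalar, we write $xb_{s,\tau}=(xy_1)y_2$, with $y_1$ and $y_2$ distributed as $b_{s/2,\tau/2}$, and use the same two results.
\end{proof}

\section{The general polynomial case}

\subsection{Factorization into simple systems}

Let $\K$ be an algebraically closed field. We call an $m\times m$ matrix $L$ over $\K\langle t_1,\dots,t_n\rangle$ \emph{separated} if its rows are grouped into blocks $L_i$ with entries in $\K[t_i]$. We call it \emph{irreducible} if, in addition, each $L_i$ consists of the first rows of an element of $GL_m(\K[t_i])$, and
\begin{equation}\label{irr}
\sum_i\rank_{\K(t_i)}(L_i|_Z)>\dim Z\quad\text{for all subspaces }0\ne Z\ne\K^m .
\end{equation}

\begin{lemma}\label{factor.lem}
Every separated matrix is a finite product of matrices of the following two kinds:
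\begin{enumerate}
\item matrices that are invertible over $\K\langle t_1,\dots,t_n\rangle$;
\item matrices $M\oplus I$, where $M$ is irreducible, or is the $1\times1$ matrix $t_i-\alpha$ with $\alpha\in\K$, or is the $1\times 1$ matrix $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $m$. By the Smith normal form, $L_i=U_i\Delta_i\tilde L_i$, where $U_i$ is invertible over $\K[t_i]$, $\Delta_i$ is square and diagonal, and $\tilde L_i$ consists of the first rows of an invertible matrix. Since $\bigoplus U_i\Delta_i$ is a product of the required kind, we may assume $L=\tilde L$.

If $L$ is not irreducible, take a subspace $Z$ violating \eqref{irr}. After invertible row operations over $\K[t_i]$, all but $\rank(L_i|_Z)$ of the rows of $L_i$ vanish on $Z$. In total, at least $m-\dim Z$ rows vanish on $Z$. After a change of basis and a permutation of the rows, $L$ becomes
\[
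\begin{pmatrix}M_1&*\\0&M_2\end{pmatrix}=\begin{pmatrix}I&0\\0&M_2\end{pmatrix}\begin{pmatrix}I&*\\0&I\end{pmatrix}\begin{pmatrix}M_1&0\\0&I\end{pmatrix},
\]
where $M_1$ and $M_2$ are smaller separated matrices.
\end{proof}

\subsection{Proof of the decomposition}

\begin{proof}[Proof of Theorem \ref{poly.thm}]
The adjoint of $T$ is a matrix of the same kind in the elements $x_i^*$. So it suffices to show that $T$ is tame.

Write $T=\sum_wc_w\otimes w(x)$, where the $c_w$ are scalar matrices and $w$ runs over a finite set of words that is closed under deleting the first letter. Introduce a vector unknown $u_w$ for each word. Let $L(\lambda)$ be the square matrix whose block rows are
\[
u_{x_iw}-x_iu_w,\qquad x_iu_{x_i^{-1}w}-u_w,\qquad\sum_wc_wu_w-\lambda u_\emptyset,
\]
with one row of the first or second type for each nonempty word. Eliminating the unknowns other than $u_\emptyset$ reduces $L(\lambda)$ to $(T-\lambda)\oplus I$, by operations that do not depend on $\lambda$.

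With $t_i$ in place of $x_i$, the matrix $L$ is separated over the algebraic closure $\K$ of $\C(\lambda)$. We factor it by Lemma \ref{factor.lem}. The factors, the invertible matrices occurring in them, and the inverses of those matrices have finitely many coefficients. These are meromorphic functions on a connected compact Riemann surface that covers the $\lambda$-sphere. We remove the points over a finite set $F\cup\{\infty\}$, so that the remaining surface $\Sigma$ is unramified over $\C\setminus F$ and all the coefficients are holomorphic on it.

For an irreducible factor, the pairs $(z,Z)$ violating \eqref{irr} over $\C$ form a Zariski closed subset of the product of $\Sigma$ with a finite union of Grassmannians. Its projection to $\Sigma$ is closed. It is not all of $\Sigma$, since otherwise there would be such a subspace over $\K$. After enlarging $F$, we may therefore assume that \eqref{irr} holds at every $z\in\Sigma$.

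We now substitute $x_i$ for $t_i$. Over $|\lambda|>\|T\|$, the product is invertible, and so each factor is invertible there. In particular, the factor $0$ does not occur. We claim that every factor is tame outside a closed discrete subset of $\Sigma$. This is clear for factors of the first kind.

Consider a factor $M=x_i-\alpha(z)$. If $\alpha$ is constant, $M$ is invertible. Otherwise, since $M$ is normal,
\[
|\alpha'|\,\|u\|^2=|\langle u',M^*u\rangle-\langle Mu'+M'u,u\rangle|\le\|u'\|\,\|Mu\|+\|u\|\,\|Mu'+M'u\|.
\]
So \eqref{J} holds with $\gamma=1/2$ away from the zeros of $\alpha'$, and Lemma \ref{jordantame.lem} applies.

Finally, an irreducible factor $M$ gives a holomorphic family of systems. Nonzero polynomials in $x_i$ are injective, so the Smith normal form gives
\[
\dim(V_i\cap Z)=\dim Z-\rank_{\C(t_i)}(M_i|_Z).
\]
By \eqref{irr}, the systems are simple. To check regularity, suppose that $X_i^*PX_i$ is not invertible. Then $P^{1/2}X_i(t_0)v=0$ for some $t_0\in\spec(x_i)$ and some unit vector $v$. For $t\in\spec(x_i)$, the smallest eigenvalue of $X_i(t)^*PX_i(t)$ is at most
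\[
\|P^{1/2}X_i(t)v\|^2\le C|t-t_0|^2 .
\]
By \eqref{reg}, there is no inverse in $L^1$. Theorem \ref{family.thm} now proves the claim.

The exceptional points project to a countable set whose union with $F$ is closed. Outside this union, $L(\lambda)$ is locally a product of tame functions. Thus $T$ is tame.
\end{proof}

\section{The large-$N$ limit of the eigenvectors}\label{matrix.sec}

For an $N\times N$ matrix $T_N$, let $W_N(B)$ be the sum of the generalized eigenspaces with eigenvalues in $B$.

\begin{theorem}
Suppose $T$ has a spectral decomposition. Let $T_N$ be matrices of bounded norm that converge to $T$ in $*$-distribution and whose eigenvalue distributions converge to $\mu_T$. Let $B_1$ and $B_2$ be Borel sets whose boundaries are $\mu_T$-null.
\begin{enumerate}
\item If $\dist(B_1,B_2)\ge r$ and $\theta<\theta_r$, then all but $o(N)$ of the principal angles between $W_N(B_1)$ and $W_N(B_2)$ exceed $\theta$.
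\item If $\dist(\lambda,B_1)\ge r$ and $C>C_r$, then all but $o(N)$ of the singular values of $(T_N-\lambda)|_{W_N(B_1)}$ exceed $1/C$.
\end{enumerate}
\end{theorem}

\begin{proof}
In any tracial ultraproduct of the matrix algebras, we identify $T$ with the sequence $(T_N)$. Let $B$ be $B_1$ or $B_2$. The projections onto the spaces $W_N(B)$ define a $T$-invariant projection $p$.

Consider the logarithmic potentials of the two diagonal blocks of $T$, weighted by $\tr p$ and $1-\tr p$. Each is a decreasing limit of regularized potentials, and these are limits of the regularized potentials of the matrix blocks. As distributions, the two potentials are therefore at least those of $\mu_T|_B$ and $\mu_T|_{B^c}$, respectively. But they add up to the potential of $\mu_T$, so equality holds for both. By the uniqueness in Theorem \ref{hs.thm}, $p=p_T(B)$.

Hence $T_N$ and the two projections converge jointly in $*$-distribution to $T$, $p_T(B_1)$, and $p_T(B_2)$. The two claims now follow from Points (2) and (1) of Definition \ref{dec.def}.
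\end{proof}

The convergence hypotheses hold almost surely for polynomials in independent GUE matrices, by \cite[Theorem 1.1]{ckmyz}. By \cite[Theorem 1.2]{bckp} and \cite{bcc}, they also hold for Brownian motion in $GL(N;\C)$ started from invertible matrices of bounded norm that converge in $*$-distribution to a regular $x\ne0$. In these models, then, the eigenvectors belonging to separated regions of the plane span subspaces that stay uniformly transversal, apart from $o(N)$ directions. We have not shown that these exceptional directions are absent.

\begin{thebibliography}{99}

\bibitem{bcc} M.~Banna, M.~Capitaine, and G.~C\'ebron. Strong convergence of multiplicative Brownian motions on the general linear group. arXiv:2507.13922, 2025.

\bibitem{bcct} J.~Bennett, A.~Carbery, M.~Christ, and T.~Tao. The Brascamp--Lieb inequalities: finiteness, structure and extremals. \emph{Geom. Funct. Anal.}, 17:1343--1415, 2008.

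\bibitem{bianejfa} P.~Biane. Segal--Bargmann transform, functional calculus on matrix spaces and the theory of semi-circular and circular systems. \emph{J. Funct. Anal.}, 144:232--286, 1997.

\bibitem{bs} P.~Biane and R.~Speicher. Stochastic calculus with respect to free Brownian motion and analysis on Wigner space. \emph{Probab. Theory Related Fields}, 112:373--409, 1998.

\bibitem{bm} E.~Bierstone and P.~D. Milman. Semianalytic and subanalytic sets. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 67:5--42, 1988.

\bibitem{bckp} T.~Brailovskaya, N.~A. Cook, T.~Kemp, and F.~Parraud. Eigenvalues of Brownian motions on $\mathrm{GL}(N,\C)$. arXiv:2511.10535, 2025.

\bibitem{brown} L.~G. Brown. Lidski\u\i's theorem in the type II case. In \emph{Geometric methods in operator algebras (Kyoto, 1983)}, pages 1--35. Longman, Harlow, 1986.

\bibitem{ckmyz} B.~Collins, Y.~Kitagawa, A.~Miyagawa, W.~Yuan, and P.~Zhong. Brown measures and spectral convergence for arbitrary GUE polynomials. arXiv:2611.12785, 2026.

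\bibitem{dem} N.~Demni and T.~Hamdi. Support of the Brown measure of the product of a free unitary Brownian motion by a free self-adjoint projection. \emph{J. Funct. Anal.}, 282:109362, 2022.

\bibitem{dhk} B.~K. Driver, B.~C. Hall, and T.~Kemp. The Brown measure of the free multiplicative Brownian motion. \emph{Probab. Theory Related Fields}, 184:209--273, 2022.

\bibitem{dh} K.~Dykema and U.~Haagerup. DT-operators and decomposability of Voiculescu's circular operator. \emph{Amer. J. Math.}, 126:121--189, 2004.

\bibitem{dk} K.~Dykema and A.~Krishnaswamy-Usha. Angles between Haagerup--Schultz projections and spectrality of operators. \emph{J. Funct. Anal.}, 281, 2021.

\bibitem{dnz} K.~Dykema, J.~Noles, and D.~Zanin. Decomposability and norm convergence properties in finite von Neumann algebras. \emph{Integral Equations Operator Theory}, 90, 2018.

\bibitem{dsz} K.~Dykema, F.~Sukochev, and D.~Zanin. A decomposition theorem in $\mathrm{II}_1$-factors. \emph{J. Reine Angew. Math.}, 708:97--114, 2015.

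\bibitem{eh} S.~Eaknipitsari and B.~C. Hall. Support of the Brown measure of a family of free multiplicative Brownian motions with non-negative initial condition. arXiv:2503.19682, 2025.

\bibitem{hl} U.~Haagerup and F.~Larsen. Brown's spectral distribution measure for $R$-diagonal elements in finite von Neumann algebras. \emph{J. Funct. Anal.}, 176:331--367, 2000.

\bibitem{hs} U.~Haagerup and H.~Schultz. Invariant subspaces for operators in a general $\mathrm{II}_1$-factor. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 109:19--111, 2009.

\bibitem{hho} B.~C. Hall and C.-W. Ho. The Brown measure of a family of free multiplicative Brownian motions. \emph{Probab. Theory Related Fields}, 186:1081--1166, 2023.

\bibitem{hhspec} B.~C. Hall and C.-W. Ho. Spectral results for free random variables. Preprint, 2025.

\bibitem{hz} C.-W. Ho and P.~Zhong. Brown measures of free circular and multiplicative Brownian motions with self-adjoint and unitary initial conditions. \emph{J. Eur. Math. Soc.}, 25:2163--2227, 2023.

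\bibitem{kemp} T.~Kemp. The large-$N$ limits of Brownian motions on $\mathbb{GL}_N$. \emph{Int. Math. Res. Not.}, (13):4012--4057, 2016.

\bibitem{ln} K.~B. Laursen and M.~M. Neumann. \emph{An introduction to local spectral theory}. Oxford University Press, New York, 2000.

\bibitem{leh} F.~Lehner. Computing norms of free operators with matrix coefficients. \emph{Amer. J. Math.}, 121:453--486, 1999.

\bibitem{lin} P.~A. Linnell. Division rings and group von Neumann algebras. \emph{Forum Math.}, 5:561--576, 1993.

\bibitem{miy} A.~Miyagawa. The spectra of polynomials in free (semi)circular operators. arXiv:2603.19528, 2026.

\bibitem{put} M.~Putinar. Hyponormal operators are subscalar. \emph{J. Operator Theory}, 12:385--395, 1984.

\end{thebibliography}
\end{document}
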